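\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\lcm}{\operatorname{lcm}}

\title{Homology lens spaces with no irreducible $\SL(2,\C)$ representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

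\begin{document}

\begin{abstract}
We classify the closed, orientable 3-manifolds with no irreducible $\SL(2,\C)$ representation whose first homology is a direct sum of groups $\Z/p^e\Z$ with $p\geq 11$ and $p^e\geq 10^5$. They are $S^3$, the lens spaces, and two explicit families of graph manifolds. If the homology is a single such group, then the only examples besides lens spaces are those found by Motegi in 1988. The main new step constructs representations of manifolds with hyperbolic pieces by intersecting disks in hyperbolic Dehn surgery spaces.
\end{abstract}

\maketitle

\section{Introduction}

The fundamental group of a closed hyperbolic 3-manifold has an irreducible representation in $\SL(2,\C)$, and so do those of most Seifert fibered spaces. A manifold glued from several geometric pieces need not have one, because representations of the pieces may fail to match along the tori. We say that $Y$ is \emph{$\SL(2,\C)$-reducible} if every representation $\pi_1(Y)\to\SL(2,\C)$ is reducible, and \emph{$\SL(2,\C)$-abelian} if every one has abelian image. Zentner, and then Ghosh, Sivek, and Zentner, used instanton gauge theory to classify such manifolds for several homology groups.

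\begin{theorem}[\cite{zentner,gsz,gsz2}]\label{thm:known}
Let $Y$ be a closed, orientable 3-manifold such that $H_1(Y;\Z)$ is trivial, $2$-torsion, $3$-torsion, or $\Z/4\Z$. If $Y$ is $\SL(2,\C)$-reducible, then it is $S^3$, a lens space, or a connected sum of copies of $\RP^3$.
\end{theorem}

This statement does not extend to all homology groups. Motegi \cite{motegi} glued the exteriors of two nontrivial torus knots, identifying the meridian of each with the Seifert fiber of the other. The resulting manifold $Y(T_{a,b},T_{c,d})$ is toroidal and $\SL(2,\C)$-abelian (see also \cite[Lemma~5.1]{ni-zhang}), and its homology is cyclic of order $|abcd-1|$. We prove that for all but finitely many powers of primes $p\geq 11$, there are no other exceptions.

\begin{theorem}\label{thm:prime-power}
Let $Y$ be a closed, orientable 3-manifold with $H_1(Y;\Z)\cong\Z/p^e\Z$, where $p\geq 11$ is prime and $p^e\geq 10^5$. Then there is an irreducible representation $\pi_1(Y)\to\SL(2,\C)$ unless $Y$ is a lens space or one of the manifolds $Y(T_{a,b},T_{c,d})$.
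\end{theorem}

For other homology groups the list is slightly longer. We write $D^2(c,d)$ for any Seifert fibered space over a disk with two singular fibers, of orders $c,d\geq 2$.

\begin{definition}\label{def:standard}
A closed 3-manifold is \emph{standard} if it is $S^3$, a lens space, or of one of the following two types.

\emph{Type I.} Take a nontrivial torus knot $T_{a,b}\subset S^3$, and a nullhomologous torus knot with exterior $D^2(c,d)$ in $S^3$ or a lens space. Glue their exteriors, identifying the meridian of each with the Seifert fiber of the other.

\emph{Type II.} Let $E$ be the exterior of the connected sum of a nontrivial torus knot $T_{a,b}$ with the core of a Heegaard solid torus in a lens space of order $s\geq 2$. Thus $E$ is the union of the exterior of $T_{a,b}$ and a cable space, whose fiber $\phi$ is the meridian. Filling the cable space along the Seifert fiber of the torus knot exterior gives a solid torus bounded by $\partial E$; let $\gamma$ be its meridian. Construct $(E',\phi',\gamma')$ in the same way from $T_{c,d}$ and a lens space of the same order $s$. Glue $E$ to $E'$, identifying $\phi$ with $\gamma'$ and $\gamma$ with $\phi'$ as slopes.
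\end{definition}

We allow both chiralities of all torus knots. Call a finite abelian group \emph{admissible} if it is a (possibly empty) direct sum of groups $\Z/p^e\Z$ with $p\geq 11$ prime and $p^e\geq 10^5$. This includes every group whose order has no prime factor below $10^5$, and such orders have positive density. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $Y$ be a closed, orientable 3-manifold such that $H_1(Y;\Z)$ is admissible. Then $Y$ is $\SL(2,\C)$-reducible if and only if it is standard.
\end{theorem}

For graph manifolds we need a much weaker hypothesis.

\begin{theorem}\label{thm:graph}
Let $Y$ be a closed, orientable graph manifold such that $H_1(Y;\Z)$ has finite order coprime to $6$. Then $Y$ is $\SL(2,\C)$-reducible if and only if it is standard.
\end{theorem}

The $\SU(2)$-abelian graph manifolds with one JSJ torus were classified by Bascap\`e \cite{bascape}, and manifolds of type I occur among them. Those of type II have three JSJ tori.

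\begin{corollary}\label{cor:main}
Suppose that $H_1(Y;\Z)$ is admissible. Then $\pi_1(Y)$ has an irreducible $\SL(2,\C)$ representation if $Y$ has a hyperbolic JSJ piece, if $H_1(Y;\Z)$ is not cyclic, or if $Y$ is not a Heegaard Floer L-space. Moreover, only finitely many manifolds with a given admissible homology group are $\SL(2,\C)$-reducible.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:prime-power} and Corollary~\ref{cor:main}]
By Proposition~\ref{prop:examples}, standard manifolds are L-spaces with cyclic homology. In types I and II the orders are
\begin{equation}\label{eq:orders}
\gcd(c,d)\cdot\big(|ab|\lcm(c,d)\pm1\big)\qquad\text{and}\qquad s\cdot\big(s^2|abcd|\pm1\big)
\end{equation}
respectively. The order therefore bounds all of the parameters, and each choice of parameters gives finitely many manifolds. In both products the two factors are coprime, so a prime power occurs only in type I with $\gcd(c,d)=1$. These are Motegi's manifolds.
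\end{proof}

Some hypothesis on the homology is necessary: Remark~\ref{rem:even} describes an $\SL(2,\C)$-abelian manifold with a hyperbolic piece and homology of order $76$. We do not know whether Theorem~\ref{thm:main} holds for all orders coprime to $6$. Our argument does not reach two hyperbolic pieces glued with their longitudes at a small distance greater than $1$. We have not tried to optimize the constant $10^5$.

\subsection{Strategy}

A representation of a toroidal manifold is a pair of representations of the two sides that agree on the torus. We therefore ask which characters $H_1(\partial M)\to\C^*$ extend to $\PSL(2,\C)$ representations of a given side $M$.

\subsubsection*{Lines of characters}
Seifert fibered pieces supply entire subgroups of the character torus, which we call lines. Two lines meet in a number of points given by an intersection number. The absence of irreducible representations forces many intersection numbers to be $\pm1$, and solving these equations proves Theorem~\ref{thm:graph}.

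\subsubsection*{Disks of characters}
A hyperbolic piece supplies an algebraic curve instead. One would like to intersect two such curves by B\'ezout's theorem, but all of the intersections might lie at infinity or at characters that do not glue. We work near the complete structures. Using a theorem of Hodgson and Kerckhoff \cite{hk} and the Schwarz lemma, we find in each curve a nearly flat disk of universal radius, whose direction is the cusp shape. If the two cusp shapes are far apart, then Minkowski's theorem and Brouwer's theorem give a second intersection point, away from the complete structures. There the representations do glue.

Homology is what forces the shapes apart. If $Y$ is $\SL(2,\C)$-reducible, then the longitude of each side is an exceptional slope for the other, and so it is short on the opposite cusp. The distance between the two longitudes is the order of a summand of $H_1(Y)$.

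\subsubsection*{Minimal counterexamples}
Following \cite{gsz,gsz2}, we use degree-1 maps and a theorem of Rong to pass to a minimal counterexample. Gauge theory is needed only when the longitudes are at distance $1$, where we adapt the splicing argument of \cite{zentner,lpcz,gsz}. Torus knot pieces are eliminated using distance bounds for exceptional Dehn fillings, and what remains is handled by the disks.

\subsection{Organization}
We introduce lines in \S\ref{sec:lines} and use them in \S\ref{sec:graph} to prove Theorem~\ref{thm:graph}. In \S\ref{sec:disks} we construct and intersect the disks. We prove Theorem~\ref{thm:main} in \S\ref{sec:hyperbolic}.

\section{Lines of characters}\label{sec:lines}

All 3-manifolds are compact, connected, and orientable, and we use geometrization throughout. We write $G=\PSL(2,\C)$, and we call a representation in $G$ \emph{irreducible} if it fixes no point of $\mathbb{CP}^1$. If $|H_1(Y)|$ is odd, then $H^2(Y;\Z/2\Z)=0$, so every representation $\pi_1(Y)\to G$ lifts to $\SL(2,\C)$. In that case $Y$ is $\SL(2,\C)$-reducible exactly when it has no irreducible representation in $G$.

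\subsection{Manifolds with torus boundary}

Let $M$ have torus boundary and $b_1(M)=1$. We call $M$ a \emph{knot manifold} if it is also irreducible and boundary-incompressible. We identify slopes with primitive classes in $H_1(\partial M)$ up to sign, and we write $v\cdot v'$ for the intersection pairing.

Let $\ell_M$ generate the kernel of $H_1(\partial M)\to H_1(M)$. It is a multiple of a slope $\lambda_M$, the rational longitude. Let
\[ t(M)=H_1(M,\partial M), \]
which by duality is isomorphic to the torsion subgroup of $H_1(M)$. For any slope $\gamma$ there is an exact sequence
\begin{equation}\label{eq:homology}
0\to H_1(\partial M)/\langle \ell_M,\gamma\rangle\to H_1(M(\gamma))\to t(M)\to 0.
\end{equation}
If $\ell_M=\pm\lambda_M$, then intersection with a Seifert surface splits this sequence. If $M$ is contained in a closed manifold $Y$, then $t(M)$ is a quotient of $H_1(Y)$. Similarly, if $M\subset M^+$ then $t(M)$ is a quotient of $t(M^+)$.

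\begin{lemma}\label{lem:torsion}
Let $Y$ be $\SL(2,\C)$-reducible with $|H_1(Y)|$ odd. Then $Y$ is irreducible, and whenever $Y=M\cup_{T^2}M'$ we have $t(M)=0$ or $t(M')=0$.
\end{lemma}

\begin{proof}
A free product of two nontrivial abelian groups of odd order has an irreducible $\SL(2,\C)$ representation: send the factors onto nontrivial cyclic groups with no common eigenvector. The second claim follows because $\pi_1(Y)$ surjects onto $t(M)*t(M')$. For the first, every summand of $Y$ is $\SL(2,\C)$-reducible, so by Theorem~\ref{thm:known} every nontrivial summand has nontrivial homology.
\end{proof}

We identify $\C^*$ with the diagonal subgroup of $G$.

\begin{definition}
We say that $M$ \emph{realizes} a character $\chi:H_1(\partial M)\to\C^*$ if $\chi$ extends to a representation $\pi_1(M)\to G$. A nonzero class $v\in H_1(\partial M)$ is a \emph{line} of $M$ if $M$ realizes every $\chi$ with $\chi(v)=1$. A slope $\phi$ is \emph{neutral} for $M$ if $|v\cdot\phi|=1$ for every line $v$ of $M$.
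\end{definition}

Since $\C^*$ is divisible, abelian representations show that $\ell_M$ is a line. If a multiple of $v$ is a line, then so is $v$.

\subsection{Nodes}

A \emph{node} in a rational homology sphere $Y$ is a submanifold $P\cong\Sigma\times S^1$, where $\Sigma$ is a pair of pants. Its boundary tori $T_0,T_1,T_2$ bound three complementary pieces $M_0,M_1,M_2$, which we call its \emph{ends}. The group $H_1(P)$ is generated by the fiber $\phi$ and the boundary curves $x_i\subset T_i$ of $\Sigma$, subject to $x_0+x_1+x_2=0$.

For $v=dx_i+n\phi\in H_1(T_i)$ we put $d(v)=|d|$, and we put $\tau(v)=n/d$ if $d\neq 0$. Then
\begin{equation}\label{eq:det}
|v\cdot v'|=d(v)\,d(v')\,|\tau(v)-\tau(v')|
\end{equation}
whenever the right side is defined.

Let $v$ and $e$ be nonzero classes on two different tori, with $d(e)\neq0$. The subgroup $\langle v,e\rangle\subset H_1(P)$ meets the homology of the third torus in a cyclic group, and we let $v*e$ be a generator. If $v=k\phi$, then $v*e=\pm k\phi$. Otherwise
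\begin{equation}\label{eq:star}
d(v*e)=\lcm(d(v),d(e)),\qquad \tau(v*e)=-\tau(v)-\tau(e).
\end{equation}

We will often use the following consequences. Let $\eta\in H_1(T_0)$ have $d(\eta)=1$, let $e\in H_1(T_2)$ have $d(e)=s\neq0$, and put $\gamma=\eta*e\in H_1(T_1)$. Then $d(\gamma)=s$, and for suitable choices of signs we have
\begin{equation}\label{eq:twist}
(\eta+n\phi)*e=\gamma-sn\phi\qquad(n\in\Z).
\end{equation}
For every nonzero $v\in H_1(T_1)$ we also have
\begin{equation}\label{eq:gcd}
|(v*e)\cdot\eta|=\frac{|v\cdot\gamma|}{\gcd(d(v),s)}.
\end{equation}
Indeed, if $d(v)\neq0$ then both sides equal $\lcm(d(v),s)\,|\tau(v)+\tau(e)+\tau(\eta)|$, and if $v=k\phi$ then both equal $|k|$.

\begin{lemma}\label{lem:node}
Let $P$ be a node in $Y$, and let $M=P\cup M_1\cup M_2$.
\begin{enumerate}
\item If $v$ and $e$ are lines of $M_1$ and $M_2$, with $d(e)\neq0$, then $v*e$ is a line of $M$. If $v=\ell_{M_1}$ and $e=\ell_{M_2}$, then $v*e=\pm\ell_M$.
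\item If $\phi$ is neutral for neither $M_1$ nor $M_2$, then $\phi$ is a line of $M$.
\item If $Y$ is $\SL(2,\C)$-reducible and $|H_1(Y)|$ is coprime to $6$, then $\phi$ is neutral for at least one end of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
A character of $H_1(T_0)$ that kills $v*e$ extends to $H_1(P)/\langle v,e\rangle$, and then it extends over $M_1$ and $M_2$. The Mayer--Vietoris sequence shows that the kernel of $H_1(P)\to H_1(M)$ is $\langle\ell_{M_1},\ell_{M_2}\rangle$. This proves (1).

If $\phi$ is not neutral for $M_i$, then $M_i$ has a line $v_i$ with $d(v_i)\neq1$. Choose a prime $p_i$ dividing $d(v_i)$, taking $p_i=5$ if $d(v_i)=0$. Then any representation of $\pi_1(P)$ that kills $\phi$ and sends $x_i$ to an element of order $p_i$ extends over $M_i$.

Every triple of complex numbers is the triple of traces of some $A_1,A_2,A_1A_2\in\SL(2,\C)$. So there are elements of $G$ of orders $p_1$ and $p_2$ whose product is any given nontrivial diagonal element. This proves (2), since the trivial character is always realized.

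For (3), suppose that $\phi$ is neutral for no end. Unless $p_0=p_1=p_2=3$, the $(p_0,p_1,p_2)$ triangle group is spherical or hyperbolic, and so it is an irreducible subgroup of $G$. The resulting representation of $\pi_1(P)$ extends to $\pi_1(Y)$, a contradiction. If every $p_i$ is $3$, then we send each $x_i$ to the same diagonal element of order $3$ and extend to $\pi_1(Y)$. The extension is reducible, and its diagonal part is a character of $H_1(Y)$ of order divisible by $3$. This is again a contradiction.
\end{proof}

A manifold $M=D^2(a,b)$ is the union of a node and two solid tori, and its fiber $h$ is neutral for neither solid torus. Hence
\begin{equation}\label{eq:leaf}
h\text{ and }\ell_M\text{ are lines of }M,\qquad |h\cdot\ell_M|=\lcm(a,b),\qquad t(M)\cong\Z/\gcd(a,b)\Z.
\end{equation}
If $t(M)=0$, then $M$ is the exterior of a torus knot in $S^3$. In that case the meridian is the only slope at distance $1$ from both $h$ and $\lambda_M$.

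\section{Graph manifolds}\label{sec:graph}

\subsection{The standard manifolds}

\begin{lemma}\label{lem:build}
Let $Y=M\cup_{T^2}M'$, where $M$ is the exterior of a positive torus knot $T_{a,b}$ and $M'$ is a knot manifold. Use the usual coordinates for slopes on $\partial M$, so that the fiber $h$ is $ab$. Suppose that
\begin{enumerate}
\item $\ell_{M'}$ is primitive, with slope $ab\pm\frac1v$ for some integer $v\geq2$;
\item $M'(h)$ is $S^3$ or a lens space;
\item and $M'(n)$ is an $\SL(2,\C)$-abelian L-space for every $n\in\Z$.
\end{enumerate}
Then $Y$ is an $\SL(2,\C)$-abelian L-space, and $H_1(Y)\cong H_1(M'(0))$.
\end{lemma}

\begin{proof}
The last claim holds because $M$ is a homology solid torus. Let $\rho:\pi_1(Y)\to\SL(2,\C)$ be a representation, and let $\mu$ be the meridian of $M$.

If $\rho|_M$ is non-abelian, then $\rho(h)=\pm1$. By (2) the image of $\rho|_{M'}$ is cyclic modulo $\pm1$, so it is abelian and $\rho(\ell_{M'})=1$. Since $h$ and $\ell_{M'}$ generate $H_1(\partial M)$, we get $\rho(\mu)=\pm1$. Then $\rho|_M$ is central, a contradiction.

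Thus $\rho|_M$ is abelian, so $\rho|_{M'}$ factors through $M'(0)$ and is abelian too. If $\rho(\mu)=\pm1$, then $\rho|_M$ is central. Otherwise both images lie in the centralizer of $\rho(\mu)$, which is abelian. In either case $\rho$ is abelian.

If a knot manifold has two L-space fillings, then its L-space slopes form an interval that omits the rational longitude \cite{rr}. For $M'$ this interval contains every integer, so its interior contains all slopes outside $[ab-1,ab+1]$. For $M$ the interval is $[ab-a-b,\infty]$, whose interior contains $[ab-1,ab+1]$. By the gluing theorem of Hanselman, Rasmussen, and Watson \cite{hrw}, a union of two knot manifolds is an L-space if the interiors of their L-space intervals cover all slopes. So $Y$ is an L-space.
\end{proof}

\begin{proposition}\label{prop:examples}
Every standard manifold is an $\SL(2,\C)$-abelian L-space with cyclic homology. In types I and II the orders are given by \eqref{eq:orders}.
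\end{proposition}

\begin{proof}
This is clear for $S^3$ and lens spaces. In the other cases we orient $Y$ so that $T_{a,b}$ is positive, and we apply Lemma~\ref{lem:build} to its exterior $M$.

In type I we have $M'=D^2(c,d)$, with fiber $\mu$. By \eqref{eq:homology}, the condition that the core of $M'(h)$ be nullhomologous says that $|\ell_{M'}\cdot h|=1$. So hypothesis (1) holds with $v=\lcm(c,d)$. Every integer slope is at distance $1$ from the fiber of $M'$ and differs from $\lambda_{M'}$, so every $M'(n)$ is $S^3$ or a lens space. The order of $H_1(M'(0))$ is given by \eqref{eq:homology}.

In type II write $E=M\cup C$, where $C$ is the cable space, so that $M'=C\cup E'$. Let $e$ be the meridian of the singular fiber of $C$. Then $\gamma=h*e$ and $|\gamma\cdot\phi|=s$. By \eqref{eq:twist}, the filling $C(n)$ is a solid torus with meridian
\[ v_n=\gamma\pm s(n-ab)\phi. \]
The same computation in $E'$ shows that $\ell_{E'}=\pm\phi\pm s\,cd\,\gamma$. Now \eqref{eq:star} and \eqref{eq:gcd} show that $\ell_{M'}=\ell_{E'}*e$ meets $\mu$ in $s^2|cd|$ points and meets $h$ in one point. This gives hypothesis (1).

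Next, $M'(h)=E'(\phi')$ is a lens space. For $n\neq ab$ we have $M'(n)=E'(v_n)$, where
\[ |v_n\cdot\phi'|=s^2|n-ab|,\qquad |v_n\cdot\gamma'|=s. \]
Filling the cable space of $E'$ along $v_n$ therefore gives a manifold $D^2(s,s^2|n-ab|)$. Its fiber is the meridian of $T_{c,d}$, and by \eqref{eq:gcd} its class $\ell$ meets the Seifert fiber of the exterior of $T_{c,d}$ once. So $M'(n)$ is of type I, and Lemma~\ref{lem:build} applies. Taking $n=0$ gives the homology.
\end{proof}

\begin{remark}\label{rem:even}
Let $M$ be the exterior of a hyperbolic knot in $S^3$ with a lens space surgery of integer slope $n$, such as the $(-2,3,7)$ pretzel knot with $n=19$. Let $N$ be the twisted $I$-bundle over the Klein bottle, with $\pi_1(N)=\langle a,b\mid aba^{-1}=b^{-1}\rangle$. Glue $a^2$ to the meridian and $b$ to the slope $n$. The result has homology of order $4n$, and we claim that it is $\SL(2,\C)$-abelian.

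If $\rho(a^2)=\pm1$, then $\rho|_M$ is central, and so the image of $\rho$ is generated by $\rho(a)$ and central elements. Otherwise $\rho|_N$ is abelian, so $\rho(b)=\pm1$ and $\rho|_M$ is abelian. Then the whole image lies in the abelian centralizer of $\rho(a^2)$.
\end{remark}

\subsection{The classification}

For the rest of this section, $Y$ is an $\SL(2,\C)$-reducible graph manifold with $|H_1(Y)|$ coprime to $6$, other than $S^3$ or a lens space. It is irreducible by Lemma~\ref{lem:torsion}, and the bases of its Seifert pieces are orientable and planar because $H_1(Y;\Z/2\Z)=0$.

Cut the Seifert pieces along vertical tori into nodes and neighborhoods of singular fibers. The nodes are the vertices of a nonempty tree. Each end of a node is either a knot manifold or a solid torus whose meridian $e$ has $d(e)\geq2$. In the first case we call the node adjacent to its boundary its \emph{root}. We say that an end of a node is \emph{neutral} if the fiber of the node is neutral for it. A solid torus is never neutral.

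\begin{lemma}\label{lem:two-lines}
Every end $M$ that is a knot manifold has lines $v,v'$ with $|v\cdot v'|\geq5$. In particular, every end has a line $e$ with $d(e)\neq0$.
\end{lemma}

\begin{proof}
If $M=D^2(a,b)$ this follows from \eqref{eq:leaf}, since $\gcd(a,b)$ divides $|H_1(Y)|$ and so is $1$ or at least $5$. Otherwise the root of $M$ has an end $M_1\subset M$ that is a knot manifold. By induction, $M_1$ has lines $v,v'$ as claimed, and the other end $M_2\subset M$ has a line $e$ with $d(e)\neq0$. Then $v*e$ and $v'*e$ are lines of $M$. By \eqref{eq:det} and \eqref{eq:star}, their intersection number is at least $|v\cdot v'|$ in absolute value. This is also immediate when $v$ or $v'$ is a multiple of the fiber.
\end{proof}

\begin{lemma}\label{lem:partners}
Every node $P$ has exactly one neutral end. If $P'$ is the root of this end, then the neutral end of $P'$ is the one containing $P$.
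\end{lemma}

\begin{proof}
By Lemma~\ref{lem:node}(3), the node $P$ has a neutral end $M'$. Let $P'$ be its root, let $M_1,M_2\subset M'$ be the other ends of $P'$, and let $\phi,\phi'$ be the fibers of $P,P'$. We compute $d$ and $\tau$ in $P'$.

Suppose first that $\phi\neq\phi'$ as slopes. Every line $v$ of $M'$ with $d(v)\neq0$ then satisfies $|\tau(v)-\tau(\phi)|\leq1$, by \eqref{eq:det}. If $M_1$ were neutral, then by Lemma~\ref{lem:two-lines} it would have two lines with $d=1$ whose values of $\tau$ differ by at least $5$. Combining these with a line of $M_2$ as in \eqref{eq:star} would give two lines of $M'$ whose values of $\tau$ differ by at least $5$, which is impossible. So neither $M_1$ nor $M_2$ is neutral, and the end of $P'$ containing $P$ must be. Reversing the roles of $P$ and $P'$, we see that $M'$ is the only neutral end of $P$.

Now suppose that $\phi=\phi'$. A line of $M_1$ or $M_2$ with $d\neq1$ would give a line of $M'$ with $d\neq1$, so both $M_1$ and $M_2$ are neutral. Since $P'$ has two neutral ends, the previous paragraph shows that the root of $M_1$ has the same fiber as $P'$. We may then repeat the argument with $P'$ and $M_1$ in place of $P$ and $M'$. This continues forever, which is impossible in a finite tree.
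\end{proof}

We call $P$ and $P'$ \emph{partners}, and we call the torus between them \emph{paired}. Any other torus between two nodes is \emph{unpaired}. By Lemma~\ref{lem:node}(2), the fiber $\phi'$ of $P'$ is a line of the neutral end $M'$ of $P$. So $|\phi\cdot\phi'|=1$, and every line of $M'$ has the form $\pm(\phi'+n\phi)$. By Lemma~\ref{lem:two-lines}, one of these has $|n|\geq3$.

\begin{lemma}\label{lem:unpaired}
Let $T$ be an unpaired torus between nodes $P$ and $Q$, with fibers $\phi$ and $\psi$ and with partners having fibers $\phi'$ and $\psi'$. Then the remaining ends of $P$ and $Q$ are solid tori, with meridians $e$ and $f$ say, and
\[ \phi'*e=\pm\psi,\qquad \psi'*f=\pm\phi,\qquad |e\cdot\phi|=|f\cdot\psi|=|\phi\cdot\psi|. \]
Moreover, if $M$ is the side of the paired torus of $P$ that contains $P$, then $t(M)\neq0$.
\end{lemma}

\begin{proof}
To begin with, let $e$ and $f$ be any lines of the remaining ends such that $s=|e\cdot\phi|$ and $s'=|f\cdot\psi|$ are nonzero. Put $\gamma=\phi'*e$ and $\delta=\psi'*f$, both in $H_1(T)$. By \eqref{eq:twist}, the side of $T$ containing $P$ has lines $\gamma$ and $\gamma-sn\phi$. Likewise the side containing $Q$ has lines $\delta$ and $\delta-sn'\psi$ with $s$ replaced by $s'$; that is, its lines include
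\[ \delta\quad\text{and}\quad\delta-s'n'\psi. \]
Here we may take $|n|,|n'|\geq3$.

If $v$ is a line of the side containing $Q$, then $v*e$ is a line of $M$. Since $\phi'$ is neutral for $M$, equation \eqref{eq:gcd} shows that $v\cdot\gamma$ divides $s$. Symmetrically, $v\cdot\delta$ divides $s'$ for every line $v$ of the side containing $P$. In particular, $D=|\gamma\cdot\delta|$ divides both $s$ and $s'$. If $\psi\cdot\gamma\neq0$, then
\[ s\geq|(\delta-s'n'\psi)\cdot\gamma|\geq3s'-D\geq2s'. \]
Similarly, if $\phi\cdot\delta\neq0$ then $s'\geq2s$.

These inequalities cannot both hold, so by symmetry we may assume that $\gamma=k\psi$ for some $k\in\Z$. Then $D=|k|s'$, so $k=\pm1$ and $s'=D$ divides $s$. This rules out $s'\geq2s$, so $\delta$ is a multiple of $\phi$, and the same reasoning gives $\delta=\pm\phi$ and $s=D$. Thus $s=s'=|\phi\cdot\psi|$, whichever lines $e$ and $f$ we chose.

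Suppose that the remaining end of $P$ is a knot manifold. Its boundary is then a second unpaired torus. Let $\psi_2$ be the fiber of its root, and put $s_2=|\phi\cdot\psi_2|$. By what we have just proved, $s_2\geq1$ and this end has a line $\pm\phi-s_2n_2\psi_2$ with $|n_2|\geq3$. Taking this line as $e$ gives $s=s_2^2|n_2|>s_2$. Exchanging the two unpaired tori gives $s_2>s$, a contradiction. So the remaining ends of $P$ and $Q$ are solid tori, and $s\geq2$.

Finally, by Lemma~\ref{lem:node}(1) and \eqref{eq:twist}, the class $\ell$ of the side of $T$ containing $Q$ has the form $\pm\phi+sm\psi$. So $s$ divides $\ell\cdot\phi$. Label the tori of $P$ so that $T_0=\partial M$, and let $\zeta$ be a primitive $s$th root of unity. The character of $H_1(P)$ given by
\[ \phi\mapsto1,\qquad x_0\mapsto1,\qquad x_1\mapsto\zeta,\qquad x_2\mapsto\zeta^{-1} \]
kills $\ell$ and $e$, so it extends to $H_1(M)$. It is nontrivial but is trivial on $\partial M$, and hence $t(M)\neq0$.
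\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
One direction is Proposition~\ref{prop:examples}. For the other, every node of $Y$ has one paired torus and at most one unpaired torus, so the tree of nodes is a path whose tori are alternately paired and unpaired. By Lemmas~\ref{lem:torsion} and~\ref{lem:unpaired}, two partners cannot both have an unpaired torus. So there are two or four nodes.

If there are two, then $Y=M\cup M'$ with both sides of the form $D^2(\cdot,\cdot)$, and we may assume that $t(M)=0$. Then $M$ is a torus knot exterior. The fiber of $M'$ is neutral for $M$, so it is the meridian. The fiber $h$ of $M$ is neutral for $M'$, so $|\ell_{M'}\cdot h|=1$. Thus $Y$ is of type I.

If there are four, then the two outer pieces have $t=0$ by the same two lemmas, so they are torus knot exteriors. The fibers of their partners are their meridians, and Lemma~\ref{lem:unpaired} says that the middle torus is glued as in type II.
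\end{proof}

\section{Disks of characters}\label{sec:disks}

Let $M$ be a hyperbolic manifold with one cusp, and let $V=H_1(\partial M;\R)$. A cusp cross-section, rescaled to have area $1$, gives $V$ a Euclidean norm $\|\cdot\|$.

A hyperbolic structure on $M$ has \emph{tubular boundary} if $\partial M$ develops onto the surface at a constant distance from a geodesic, with $M$ lying on the outside. The complex lengths of peripheral elements along this geodesic then define a real linear isomorphism $H:V\to\C$, and the holonomy restricts to the character $\exp\circ H$ on the boundary. The \emph{Dehn surgery coefficient} is the class $c\in V$ with $H(c)=2\pi i$.

\begin{theorem}[{Hodgson--Kerckhoff \cite[Theorem~1.1 and \S5]{hk}}]\label{thm:hk}
Every $c\in V$ with $\|c\|>7.5832$ is the Dehn surgery coefficient of a hyperbolic structure with tubular boundary. This structure is reached from the complete one by a deformation with coefficients $c/u$ for $0<u\leq1$, and at each stage the coefficient is a local coordinate on the space of structures.
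\end{theorem}

By uniqueness of path lifting, these structures depend continuously on $c$, and near $c=\infty$ they agree with the structures given by Thurston's Dehn surgery theorem. We write $H_c$ for their complex length functions and put $H_\infty=0$.

Their holonomy representations are irreducible. Indeed, a global fixed point $\xi$ would be an endpoint of the peripheral axis, and the unit vector field pointing toward $\xi$ would descend to $M$. This field points into the tube, hence out of $M$, all along $\partial M$. But its divergence is $-2$, which contradicts the divergence theorem.

\begin{proposition}\label{prop:disk}
Let $r=\pi/8$, and let $\theta:V\to\C$ be any linear isometry. There is a continuous function $g$ on $\{|z|<r\}$ with
\[ |g(z)|\leq|z|^2/r, \]
such that for each $z\neq0$ the character $\exp\big(z\theta+g(z)\bar\theta\big)$ of $H_1(\partial M)$ extends to an irreducible representation $\pi_1(M)\to G$.
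\end{proposition}

\begin{proof}
The claim is unaffected by multiplying $\theta$ by a unit complex number. It is also unaffected by replacing $\theta$ with $\bar\theta$, since we can take complex conjugates of representations. So we may assume that $\theta$ is the translation part of the complete holonomy, suitably rescaled.

Let $U=\{\|c\|\geq8\}\cup\{\infty\}$, which is a closed disk. For $c\in U$ write
\[ H_c=f(c)\,\theta+k(c)\,\bar\theta. \]
The map $c\mapsto H_c$ is continuous and injective. The boundary characters of representations of $\pi_1(M)$ lie on an algebraic curve \cite{ccgls}, so this map takes values in a complex analytic curve in $\Hom_\R(V,\C)$. By invariance of domain, it lifts to an open embedding of the interior of $U$ into the normalization of that curve. We give the interior of $U$ the induced complex structure, for which $f$ and $k$ are holomorphic. At $\infty$ the function $f$ is a local coordinate, and $k=O(f^2)$ \cite{nz}.

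For $c\neq\infty$ the map $H_c$ is an isomorphism, so $|k(c)|\neq|f(c)|$. By continuity we have $|k|<|f|$ on all of $U\setminus\{\infty\}$. In particular, the only zero of $f$ is the simple zero at $\infty$. On $\partial U$ we have
\[ 2\pi=|H_c(c)|\leq8\big(|f(c)|+|k(c)|\big)<16\,|f(c)|, \]
so $|f|>r$ there. By the argument principle, $f$ takes each value in the disk $\{|z|<r\}$ exactly once. Put $g=k\circ f^{-1}$ on this disk. Then $g(z)/z$ is holomorphic, is bounded by $1$, and vanishes at $0$. The Schwarz lemma gives the required estimate.
\end{proof}

We will need to intersect two such disks when the boundary lattices are only commensurable.

\begin{proposition}\label{prop:intersect}
Let $M_1$ and $M_2$ be one-cusped hyperbolic manifolds. Identify the groups $\Lambda_j=H_1(\partial M_j)$ with commensurable lattices of covolume $1$ in a plane $V$, and let $w$ be the index of $\Lambda_0=\Lambda_1\cap\Lambda_2$ in each of them. Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be the two cusp norms, and write $v\cdot v'$ for the area form on $V$. Suppose that there are $y_1,y_2\in V$ with
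\[ \|y_1\|_1^2<11,\qquad\|y_2\|_2^2<11,\qquad w\,|y_1\cdot y_2|\geq10^5. \]
Then there are irreducible representations $\pi_1(M_j)\to G$ whose restrictions to the boundary are characters that agree on $\Lambda_0$.
\end{proposition}

\begin{proof}
Both norms induce the given area form. So there are a number $\sigma\geq1$ and a basis $u,u'$ of $V$, orthogonal for both norms, such that $|u\cdot u'|=1$ and
\[ \|u\|_1=\|u'\|_2=\sigma^{-1},\qquad\|u'\|_1=\|u\|_2=\sigma. \]
Then $|y_1\cdot y_2|\leq\|y_1\|_1\|y_2\|_1\leq\sigma^2\|y_1\|_1\|y_2\|_2<11\sigma^2$, and hence $\sigma^2w>9000$.

We identify $\Hom_\R(V,\C)$ with $\C^2$ by evaluating on $u$ and $u'$. Apply Proposition~\ref{prop:disk} to the isometries
\[ \theta_1=(\sigma^{-1},\,i\sigma),\qquad\theta_2=(\sigma,\,-i\sigma^{-1}) \]
to obtain functions $g_1$ and $g_2$. Put $H_j(z_j)=z_j\theta_j+g_j(z_j)\bar\theta_j$. The lattice $\Hom(\Lambda_0,\Z)\subset\R^2$ has covolume $1/w$, so by Minkowski's theorem it contains some $n\neq0$ with $|n|\leq2/\sqrt{\pi w}$. We will solve
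\begin{equation}\label{eq:match}
H_1(z_1)-H_2(z_2)=2\pi i\,n.
\end{equation}

For $z=(z_1,z_2)$, put $Az=z_1\theta_1-z_2\theta_2$ and $Bz=z_1\bar\theta_1-z_2\bar\theta_2$. Both $A$ and $B$ are $\sqrt{\sigma^2+\sigma^{-2}}$ times a unitary matrix. Writing $g(z)=(g_1(z_1),g_2(z_2))$, equation \eqref{eq:match} becomes
\[ z=A^{-1}(2\pi i\,n)-A^{-1}B\,g(z). \]
The first term on the right has norm at most
\[ \frac{4\sqrt\pi}{\sigma\sqrt w}<\frac{4\sqrt\pi}{\sqrt{9000}}<\frac{\pi}{32}=\frac r4. \]
If $|z|\leq r/2$, then the second has norm at most $|z|^2/r\leq r/4$. So Brouwer's theorem gives a solution in the ball $\{|z|\leq r/2\}$.

If $z_1=0$, then $H_2(z_2)=-2\pi i\,n$ has real rank $1$. This is impossible, because $H_2(z_2)$ is either zero or an isomorphism. So $z_1\neq0$, and likewise $z_2\neq0$. The characters $\exp H_j(z_j)$ therefore extend to irreducible representations, and they agree on $\Lambda_0$ by \eqref{eq:match}.
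\end{proof}

\section{Manifolds with hyperbolic pieces}\label{sec:hyperbolic}

\subsection{Splices}

The following is a variant of the splicing theorems of \cite{zentner,lpcz,gsz}, and we prove it by their method.

\begin{proposition}\label{prop:splice}
Let $Z$ be a standard manifold with $|H_1(Z)|$ odd, and let $K'\subset Z$ be a nullhomologous knot whose exterior $M'$ is a knot manifold. Let $M$ be the exterior of a nontrivial knot in $S^3$. Glue $M$ to $M'$, identifying the meridian of each with the longitude of the other. Then the resulting manifold has a non-abelian $\SU(2)$ representation.
\end{proposition}

\begin{proof}
We first show that $I^w_*(Z_0(K'))\neq0$, where $w$ is dual to a meridian of $K'$. Hom and Lidman \cite[Theorem~1.1]{hom-lidman} proved that if $Z_0(K')\cong Z'\#(S^1\times S^2)$, then either $K'$ is unknotted or $\dim\widehat{HF}(Z')<\dim\widehat{HF}(Z)$. The first alternative is excluded because $M'$ is a knot manifold. The second is excluded because $Z$ is an L-space, by Proposition~\ref{prop:examples}, and $|H_1(Z')|=|H_1(Z)|$. Hence
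\[ Z_0(K')\cong X\#Z'', \]
where $X$ is irreducible with $b_1(X)=1$ and $|H_1(Z'')|$ is odd.

We use complex coefficients. By \cite[Theorem~7.21]{km}, the operator $\mu(\mathrm{pt})$ on $I^w_*(X)$ has $2$ as an eigenvalue. For a bundle with odd evaluation on some surface, the framed group $I^\#$ is nonzero exactly when $\mu(\mathrm{pt})^2-4$ has nonzero kernel on $I^w_*$ \cite[Theorem~1.3]{scaduto}. Moreover $I^\#$ satisfies a K\"unneth formula for connected sums, and $I^\#(Z'')$ has Euler characteristic $|H_1(Z'')|\neq0$ \cite{scaduto}. It follows that $I^w_*(Z_0(K'))\neq0$.

Now consider the pillowcase of $\SU(2)$ representations of the gluing torus. Let $\alpha$ and $\beta$ be the angles of the meridian and the longitude of $M$, so that they are the angles of the longitude and the meridian of $M'$. The four arcs $\{\alpha=0\}$, $\{\alpha=\pi\}$, $\{\beta=0\}$, $\{\beta=\pi\}$ form a circle through the four corners. By \cite[Theorem~7.1]{zentner}, in the form stated in \cite[\S2]{gsz2}, the pillowcase image of $M$ contains a simple closed curve $\Gamma$ that avoids the arcs $\{\alpha=0\}$ and $\{\alpha=\pi\}$ and separates them.

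Suppose that a representation of $\pi_1(M')$ has $\beta\in\{0,\pi\}$. Its adjoint factors through $\pi_1(Z)$ and lifts to an $\SU(2)$ representation of $\pi_1(Z)$, which has cyclic image by Proposition~\ref{prop:examples}. So the original representation is abelian, and $\alpha=0$. In particular, the image of $M'$ misses the points $(\alpha,\beta)=(\pi,0)$ and $(\pi,\pi)$. Together with the nonvanishing of $I^w_*(Z_0(K'))$, this is the hypothesis of \cite[Proposition~3.1]{gsz}. That result gives a simple closed curve $\Gamma'$ in the image of $M'$ which separates these two points.

The curve $\Gamma'$ meets the arc $\{\alpha=\pi\}$. It also meets the union of the other three arcs, and we have seen that it can only do so along $\{\alpha=0\}$. So $\Gamma'$ meets $\Gamma$, at a point with $0<\alpha<\pi$. The corresponding representations glue, and the one on $M'$ is non-abelian because it does not kill the longitude.
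\end{proof}

\subsection{A minimal counterexample}

Suppose that Theorem~\ref{thm:main} is false. By Proposition~\ref{prop:examples}, this means that there is a non-standard, $\SL(2,\C)$-reducible manifold with admissible homology. We call such a manifold a \emph{counterexample}. Rong \cite[Theorem~3.9]{rong} proved that in an infinite sequence of degree-1 maps between closed, oriented 3-manifolds, all but finitely many maps are homotopy equivalences. So we may assume the following.

\begin{setup}\label{setup}
The manifold $Y$ is a counterexample with $|H_1(Y)|$ as small as possible, and every degree-1 map from $Y$ to a counterexample is a homotopy equivalence.
\end{setup}

By Lemma~\ref{lem:torsion} and Theorem~\ref{thm:graph}, the manifold $Y$ is irreducible and is not a graph manifold. It is not hyperbolic either. So it has an incompressible torus and a hyperbolic JSJ piece.

A \emph{leaf} of $Y$ is an atoroidal knot manifold in $Y$ bounded by an incompressible torus. Each side of an incompressible torus contains a leaf, and each leaf is either hyperbolic or of the form $D^2(a,b)$. For a leaf $M$ we write $M'$ for the closure of its complement, and we put
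\[ \Delta(M)=|\lambda_M\cdot\lambda_{M'}|. \]

\begin{lemma}\label{lem:short}
Let $M$ be a hyperbolic leaf, and let $m\eta$ be a line of $M'$, where $\eta$ is primitive and $m\geq1$. Then $m\leq6$ and $\|\eta\|^2<11$.
\end{lemma}

\begin{proof}
The class $\eta$ is also a line of $M'$. If $M(\eta)$ were hyperbolic, then its holonomy would give an irreducible representation of $\pi_1(M)$ that is diagonalizable on the boundary and kills $\eta$. This would extend to $\pi_1(Y)$, so $M(\eta)$ is not hyperbolic. By the 6-theorem \cite{agol,lackenby}, the slope $\eta$ has length at most $6$ on the maximal cusp. That cusp has area at least $3.35$ \cite{cao-meyerhoff}, so $\|\eta\|^2\leq36/3.35<11$.

Every slope has length at least $1$ on the maximal cusp. If $m\geq7$, then the orbifold filling along $m\eta$ is therefore negatively curved by the $2\pi$-theorem \cite{bleiler-hodgson}, and so it is hyperbolic by the orbifold theorem \cite{blp}. Its holonomy is diagonalizable on $\partial M$ and kills $m\eta$, and again it would extend to $\pi_1(Y)$.
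\end{proof}

\begin{lemma}\label{lem:large}
Let $M$ be a leaf with $t(M)=0$. Then $M'(\lambda_M)$ is standard, and
\[ H_1(Y)\cong\Z/\Delta(M)\Z\oplus t(M')\qquad\text{with}\qquad\Delta(M)\geq10^5. \]
\end{lemma}

\begin{proof}
Since $\lambda_M$ is nullhomologous, there is a degree-1 map $Y\to M'(\lambda_M)$ that pinches $M$ to a solid torus \cite[Proposition~4.2]{gsz}. It is surjective on $\pi_1$ and is an isomorphism on $H_1$. It kills $\lambda_M$, which is nontrivial in $\pi_1(Y)$, so it is not a homotopy equivalence. By Setup~\ref{setup}, the manifold $M'(\lambda_M)$ is standard.

Write $\ell_{M'}=m\lambda_{M'}$ with $m\geq1$. By \eqref{eq:homology}, the integer $m$ divides $|H_1(Y)|$. If $M$ is hyperbolic then $m\leq6$ by Lemma~\ref{lem:short}, so $m=1$. If $M$ is Seifert fibered, then its fiber is neutral for $M'$ by Lemma~\ref{lem:node}(3), so again $m=1$. Hence \eqref{eq:homology} splits, which gives the stated decomposition of $H_1(Y)$.

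A nontrivial summand of an admissible group has order at least $10^5$, so it remains to rule out $\Delta(M)=1$. In that case, pinching $M'$ gives a degree-1 map from $Y$ onto the homology sphere $M(\lambda_{M'})$, which must be $S^3$ by Theorem~\ref{thm:known}. Then Proposition~\ref{prop:splice}, applied with $Z=M'(\lambda_M)$, gives a contradiction.
\end{proof}

\subsection{Torus knot leaves}

We collect the distance bounds that we need. Here $\mathrm{Wh}$ denotes the Whitehead link exterior.

\begin{theorem}\label{thm:distance}
Let $P$ be a cusped hyperbolic manifold, and let $\alpha,\beta$ be slopes on one cusp with $|\alpha\cdot\beta|\geq6$.
\begin{enumerate}
\item If $P$ has more than one cusp, then $P(\alpha)$ or $P(\beta)$ is hyperbolic.
\item If $P$ has one cusp and each of $P(\alpha)$ and $P(\beta)$ is $S^3$, a lens space, or toroidal, then both are toroidal. Moreover, $P$ is the figure eight knot exterior, $\mathrm{Wh}(2)$, $\mathrm{Wh}(-5)$, or $\mathrm{Wh}(-5/2)$.
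\end{enumerate}
\end{theorem}

The four manifolds come from Gordon's theorem on pairs of toroidal fillings \cite{gordon98}. The remaining cases of (2) are in \cite{cgls,gordon-luecke,gordon99}. For (1), a non-hyperbolic filling with nonempty boundary contains an essential sphere, disk, annulus, or torus, and the bounds for all pairs of such surfaces are tabulated in \cite{gordon-survey}.

\begin{lemma}\label{lem:far}
Let $X$ be a knot manifold with a hyperbolic JSJ piece. Then $X$ does not have two fillings at distance at least $6$ that are both standard with admissible homology.
\end{lemma}

\begin{proof}
Suppose that $\alpha$ and $\beta$ are such slopes, and let $P$ be the JSJ piece containing $\partial X$. We induct on the number of JSJ pieces. We use the fact that simplicial volume is additive along spheres and incompressible tori \cite{soma}, and that it vanishes for standard manifolds.

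Suppose that $P$ is hyperbolic. If it has more than one cusp, then by Theorem~\ref{thm:distance}(1) one of $X(\alpha)$ and $X(\beta)$ has positive simplicial volume, which is impossible. Otherwise $X=P$ is one of the four manifolds in Theorem~\ref{thm:distance}(2). The last three have $2$- or $5$-torsion in their homology, and the toroidal slopes of the figure eight knot are $0$ and $\pm4$. So the homology of $X(\alpha)$ is not admissible.

Thus $P$ is Seifert fibered, with fiber $\phi$ say. Let $X_1$ be a component of $X\setminus P$ that contains a hyperbolic piece. For $\gamma=\alpha,\beta$, the torus $\partial X_1$ must compress in $X(\gamma)$. If $\gamma\neq\phi$, then $P(\gamma)$ is Seifert fibered, so this can only happen if $P(\gamma)$ is a solid torus. In that case $P$ is a cable space and $|\gamma\cdot\phi|=1$.

If one of $\alpha,\beta$ were $\phi$, then the other would be at distance at least $6$ from $\phi$, which we have just excluded. So $P$ is a cable space, of order $s$ say, and both $P(\alpha)$ and $P(\beta)$ are solid tori. By \eqref{eq:twist}, their meridians are at distance $s^2|\alpha\cdot\beta|$. Hence $X(\alpha)$ and $X(\beta)$ are fillings of $X_1$ at distance at least $6$, contrary to the inductive hypothesis.
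\end{proof}

\begin{proposition}\label{prop:no-torus}
No leaf of $Y$ is a torus knot exterior.
\end{proposition}

\begin{proof}
Suppose that $M=D^2(a,b)$ is a leaf with $\gcd(a,b)=1$, and let $h$ be its fiber. By Lemma~\ref{lem:node}(3) we have $|\ell_{M'}\cdot h|=1$, so $H_1(M'(h))\cong t(M')$. By Lemma~\ref{lem:large}, this group is admissible and is strictly smaller than $H_1(Y)$.

We claim that every representation $\pi_1(M'(h))\to G$ extends over $M$. The image of $\pi_1(\partial M)$ is cyclic. If it is diagonalizable, then the representation extends because $h$ is a line of $M$. Otherwise it is generated by a parabolic element. There are elements of $G$ of orders $a$ and $b$ whose product has trace $\pm2$, and this product is nontrivial since $a\neq b$. All parabolic elements of $G$ are conjugate, so the representation extends in this case too.

Thus $M'(h)$ is $\SL(2,\C)$-reducible, and by Setup~\ref{setup} it is standard. So is $M'(\lambda_M)$, by Lemma~\ref{lem:large}. But $|h\cdot\lambda_M|=ab\geq6$ and $M'$ has a hyperbolic JSJ piece, which contradicts Lemma~\ref{lem:far}.
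\end{proof}

\subsection{Hyperbolic leaves}

Cut $Y$ along an incompressible torus. By Lemma~\ref{lem:torsion} one side has $t=0$, and so does any leaf $M_1$ inside that side. By Proposition~\ref{prop:no-torus}, this leaf is hyperbolic. Choose a second leaf $M_2$ in the complement of $M_1$, and write
\[ Y=M_1\cup_{T_1}W\cup_{T_2}M_2, \]
where $W$ may be $T^2\times I$. Let $\lambda_j$ be the rational longitude of $M_j$, and let $y_j\subset T_j$ be the rational longitude of its complement $M_j'$. By Lemma~\ref{lem:large} we have $|\lambda_1\cdot y_1|=\Delta(M_1)\geq10^5$.

\begin{lemma}\label{lem:winding}
Both maps $H_1(T_j;\Q)\to H_1(W;\Q)$ are isomorphisms, and the two intersection forms that they induce on $H_1(W;\Q)$ agree up to sign.
\end{lemma}

\begin{proof}
Since $Y$ is a rational homology sphere, the map $H_1(\partial W;\Q)\to H_1(W;\Q)$ is onto. Its kernel is Lagrangian. So the kernel is either the graph of an isomorphism that preserves the intersection forms up to sign, which is the claim, or the sum of a line in each $H_1(T_j;\Q)$. In the second case these lines are spanned by $y_1$ and $y_2$.

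Suppose that we are in the second case. There is then a surjection $H_1(W)\to\Z$ that vanishes on $H_1(T_2)$. On $H_1(T_1)$ it is a multiple of intersection with $y_1$, so it sends $\lambda_1$ to a multiple of $\Delta(M_1)$. Since $M_1$ is a homology solid torus, it follows that
\[ t(M_2')\cong t(W(\lambda_1)) \]
surjects onto $\Z/\Delta(M_1)\Z$. Then $t(M_2)=0$ by Lemma~\ref{lem:torsion}. So $M_2$ is hyperbolic by Proposition~\ref{prop:no-torus}, and $\Delta(M_2)\geq10^5$ by Lemma~\ref{lem:large}.

The manifold $M_1'(\lambda_1)=W(\lambda_1)\cup M_2$ is standard, so it has zero simplicial volume, and $T_2$ must compress in $W(\lambda_1)$. Hence $W(\lambda_1)\cong(S^1\times D^2)\#Z$, where $H_1(Z)\cong t(W(\lambda_1))\neq0$ and the meridian of the solid torus is $y_2$. But then
\[ M_1'(\lambda_1)\cong M_2(y_2)\#Z \]
is a connected sum of two manifolds with nontrivial homology. This contradicts Lemma~\ref{lem:torsion}.
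\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:winding}, the groups $\Lambda_j=H_1(T_j)$ are commensurable lattices of the same covolume in $V=H_1(W;\R)$. They both lie in $H_1(W)/\text{torsion}$. Since $\C^*$ is divisible, any two characters of $\Lambda_1$ and $\Lambda_2$ that agree on $\Lambda_0=\Lambda_1\cap\Lambda_2$ extend to a single character of $H_1(W)$.

Suppose first that $M_2$ is Seifert fibered, say $M_2=D^2(a,b)$. By Proposition~\ref{prop:no-torus} we have $\gcd(a,b)>1$. This integer divides $|H_1(Y)|$, so $\lcm(a,b)$ has a prime factor $p\geq11$. By \eqref{eq:leaf}, the manifold $M_2$ has lines $v,v'$ with $|v\cdot v'|=\lcm(a,b)$.

Let $kv$ and $k'v'$ be their smallest positive multiples that lie in $\Lambda_1$. A character of $\Lambda_1$ that kills $kv$ extends to a character of $\Lambda_1+\Z v$ that kills $v$. It then extends over $W$ and over $M_2$. So $kv$ is a line of $M_1'$, and so is $k'v'$. Write $kv=m\eta$ and $k'v'=m'\eta'$, with $\eta,\eta'$ primitive in $\Lambda_1$ and $m,m'\geq1$. Then
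\[ kk'\lcm(a,b)=m\cdot m'\cdot|\eta\cdot\eta'|. \]
By Lemma~\ref{lem:short} we have $m,m'\leq6$ and $|\eta\cdot\eta'|\leq\|\eta\|_1\|\eta'\|_1<11$. So $p$ divides the left side but not the right, a contradiction.

Thus $M_2$ is hyperbolic. Each $y_j$ is a line of $M_j'$, so Lemma~\ref{lem:short} gives $\|y_j\|_j^2<11$. Let $w$ be the index of $\Lambda_0$ in $\Lambda_2$. The class $y_2$ is parallel to $\lambda_1$ in $V$, because both span the kernel of $V\to H_1(W\cup M_1;\R)$. So $wy_2\in\Lambda_1$ is a nonzero integer multiple of $\lambda_1$, and
\[ w\,|y_1\cdot y_2|\geq|y_1\cdot\lambda_1|=\Delta(M_1)\geq10^5. \]
Proposition~\ref{prop:intersect} now gives irreducible representations of $\pi_1(M_1)$ and $\pi_1(M_2)$ whose boundary characters agree on $\Lambda_0$. Joining them by an abelian representation of $\pi_1(W)$, we obtain an irreducible representation $\pi_1(Y)\to G$, and this lifts to $\SL(2,\C)$. So no counterexample exists.
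\end{proof}

\end{document}
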